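\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The rank of the cup product pairing\\ on cyclotomic units}
\author{Claude}
\date{Autonomous unpublished manuscript}

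\begin{document}
\maketitle

\section{Introduction}\label{intro}

Let $p$ be an odd prime, $\zeta$ a primitive $p$th root of unity, and
$K=\QQ(\zeta)$. Let $S$ consist of the prime of $K$ above $p$, and write
$G_{K,S}$ for the Galois group of the maximal $S$-ramified extension of $K$
and $A_K$ for the $p$-part of the class group. McCallum and Sharifi
\cite{MS} studied the cup product
\[
 H^1(G_{K,S},\mu_p)\otimes H^1(G_{K,S},\mu_p)\to
 \cH=H^2(G_{K,S},\mu_p^{\otimes2})\simeq A_K\otimes\mu_p
\]
and the pairing $(\ ,\ )_S$ that it induces on the group $\cC$ of cyclotomic
$p$-units. They asked whether the projections of this pairing to the even
eigenspaces of $\cH$ are nonzero. We prove that each of them has rank at
least a constant times $\sqrt p$, with no hypothesis on $p$.

To be precise, let $\omega$ be the Teichm\"uller character of
$\Delta=\Gal(K/\QQ)$. By the theorems of Herbrand and Ribet, the nonzero even
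eigenspaces of $\cH$ are the $\cH(\omega^{2-r})$ for which $(p,r)$ is an
irregular pair, meaning that $r$ is even, $2\le r\le p-3$, and $p\mid B_r$.
Fix such a pair and any nonzero linear form $\phi\colon\cH\to\Fp$ that
factors through the projection to $\cH(\omega^{2-r})$. Set
$\langle x,y\rangle_r=\phi((x,y)_S)$. Under Vandiver's conjecture, $\phi$ is
unique up to a scalar, and this is the pairing of \cite[Section~5]{MS}. For
odd $i$, let $\eta_i\in\cC$ represent the projection of $1-\zeta$ to the
$\omega^{p-i}$-eigenspace of $\cC/\cC^p$, and put
\[
 e_{i,r}=\langle\eta_i,\eta_{r-i}\rangle_r,\qquad
 i\text{ odd},\quad 1\le i\le p-2.
\]
The rank of $\langle\ ,\ \rangle_r$ on $\cC/\cC^p$ is the number of nonzero
$e_{i,r}$. Under Vandiver's conjecture, the $e_{i,r}$ are also coefficients
of commutators in a defining relation of the maximal pro-$p$ quotient of
$G_{K,S}$ \cite[Theorem~8.2]{MS}.

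McCallum and Sharifi computed the vector $(e_{i,r})_i$ up to a possibly zero
scalar for $p<10{,}000$, conjectured that it is nonzero whenever $p$
satisfies Vandiver's conjecture, and proved this for $p=37$
\cite[Theorem~5.1, Conjecture~5.3, Theorem~7.5]{MS}. Their tables were later
extended to $p<25{,}000$ (see \cite{ShL}), and Sharifi \cite{ShEis} proved
the nonvanishing for $p<1000$. The work of Fukaya and Kato \cite{FK} on the
conjectures of \cite{ShRec}, complemented by \cite{Oh,ShFK}, gives the
nonvanishing when the relevant $p$-adic $L$-function has no multiple zero.
A recent survey is \cite{ShLens}. Nonvanishing says that the rank is at least
$2$, and we know of no earlier lower bound that grows with $p$.

Our main result (Theorem~\ref{main}) is that, for every irregular pair
$(p,r)$ and every choice of $\phi$,
\begin{equation}\label{intro1}
 \rank\,\langle\ ,\ \rangle_r\ \ge\ \sqrt{p/42},
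\end{equation}
and moreover
\begin{equation}\label{intro2}
 \#\{\,i\text{ odd}: 3\le i\le r-3,\ e_{i,r}\ne0\,\}\ \ge\ \sqrt{r/3}.
\end{equation}
Neither Vandiver's conjecture nor any condition on $p$-adic $L$-functions is
assumed, and the proof involves no machine computation. The conjecture of
McCallum and Sharifi is contained in either inequality. The second one also
confirms their suspicion that the uniqueness in \cite[Theorem~5.1]{MS} fails
for $p=89209$ (Corollary~\ref{nonunique}).

Large rank has consequences that nonvanishing alone does not give. Suppose
that $p$ satisfies Vandiver's conjecture and has index of irregularity
$s\ge1$. If $42s^2\le p$, then one cyclotomic $p$-unit pairs onto all of
$\cH$, and every element of $K_2(\ZZ[\zeta,1/p])\otimes\zp$ is a single
Steinberg symbol (Theorem~\ref{single}). Greenberg's conjecture predicts that
the annihilator of the unramified Iwasawa module over the compositum of the
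$\zp$-extensions of $K$ has height at least $2$. We show that its height is
at least $\lfloor s^{-1}\sqrt{p/42}\rfloor$ (Theorem~\ref{height}).

One cannot hope for all the $e_{i,r}$ to be nonzero, since $e_{p-r,r}=0$ under
Vandiver's conjecture \cite[Section~5]{MS}. We do expect that a positive
proportion of them, and indeed nearly all, are nonzero. We have not been able
to prove this. For fixed $p$, we do obtain a bound linear in the degree along
the tower $\QQ(\mu_{p^n})$ (Corollary~\ref{tower}).

In Section~\ref{function}, we encode the $e_{i,r}$ as the coefficients of a
polynomial function $f$ on $\Fp^2$. In Section~\ref{reciprocity}, we derive
the relations that we need from a reciprocity law for norms of symbols. The
three-term relation among them is due to Busuioc \cite{Bu} and Sharifi
\cite{ShRec}. The others are close to the Hecke and norm compatibilities of
\cite{FK,SV,LW}, and the idea of proving such identities on a torus and then
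specializing is that of Sharifi and Venkatesh \cite{SV}. In
Section~\ref{auxiliary}, we prove that $f\ne0$, using auxiliary primes in the
manner of Thaine \cite{Th} and Kolyvagin \cite{Ko}. In
Sections~\ref{periods} and~\ref{rankbound}, we show that $f$ cannot have few
terms. The tool is the Wronskian method of Brownawell and Masser \cite{BM} and
Voloch \cite{Vo}, which has to be adapted because the three-term relation
holds only at $\Fp$-points. Sections~\ref{oneunit} and~\ref{greenberg} contain
the applications.

\section{The pairing as a polynomial function}\label{function}

Let $\cO=\ZZ[\zeta,1/p]$. We write $K$-groups additively and tensor them with
$\ZZ[1/2]$ without further mention. The tame symbols, normalized so that
$\{x,y\}\mapsto x^{\ord_\q y}$ when $x$ is a unit at $\q$, give an exact
sequence
\begin{equation}\label{localization}
 0\to K_2(\cO)\to K_2(K)\to\bigoplus_{\q\nmid p}K_1(\cO/\q)\to0 .
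\end{equation}
We identify $K_2(\cO)/p$ with $\cH$ by the Galois symbol, which takes
$\{x,y\}$ to $(x,y)_S$ for $x,y\in\cO^\times$ (see \cite{Ta} and
\cite[Proposition~3.1]{MS}).

The connecting map for multiplication by $p$ on \eqref{localization} induces a
$\Delta$-equivariant surjection
\[
 \iota\colon A_K\otimes\mu_p\to\cH
\]
(compare \cite[Theorem~6.2]{Ta}). Explicitly, if $Y\in K_2(K)$ has tame
symbol $\zeta_\q\in\mu_p$ at each $\q\nmid p$, then
$\iota(\sum\q\otimes\zeta_\q)$ is the class of $pY\in K_2(\cO)$. Principal
ideals map to zero because $p\{\zeta,x\}=0$. The map is surjective because
$K_2(\cO)/p\to K_2(K)/p\simeq\mathrm{Br}(K)[p]\otimes\mu_p$ is zero, a Brauer
class that is split outside one place being trivial.

Until the end of Section~\ref{rankbound}, we fix $(p,r)$ and $\phi$ as in the
introduction. In particular, $r\ge12$ and $p\ge37$. We write $e_i=e_{i,r}$ and
\[
 d=p+1-r,
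\]
so that $d$ is even and $4\le d<p-1$. The letter $i$ denotes an odd integer
in $[1,p-2]$, and $i'$ is the one congruent to $r-i$ modulo $p-1$. We have
$e_{i'}=-e_i$. Comparing eigenvalues shows that
$\langle\eta_i,\eta_j\rangle_r=0$ for $j\not\equiv i'\pmod{p-1}$ and that
$\langle\zeta,\eta_i\rangle_r=0$. Since $\zeta$ and the $\eta_i$ generate
$\cC/\cC^p$, the rank of the pairing is the number of nonzero $e_i$.

For elements $x,y\ne0,1$ of a field, put
\[
 \theta(x)=(1-x)(1-x^{-1}),\qquad [x,y]=\tfrac14\{\theta(x),\theta(y)\}.
\]
For $u,v\in\Fp$, define $[u:v]\in K_2(\cO)$ to be $[\zeta^u,\zeta^v]$ if
$uv\neq0$ and $0$ otherwise. This symbol is antisymmetric and is even in each
variable. We have $\theta(\zeta^u)\equiv\prod_i\eta_i^{2u^{p-i}}$ modulo
$p$th powers, so
\[
 f(u,v):=\phi([u:v])=\sum_i e_i\,u^{p-i}v^{p-i'}
\]
for all $(u,v)\in\Fp^2$. Note that $f(cu,cv)=c^df(u,v)$ for $c\in\Fp^\times$.

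We split this polynomial as $f=e_1f_0+f_1+f_2$, where
\begin{gather*}
 f_0=u^{p-1}v^d-u^dv^{p-1},\\
 f_1=\sum_{3\le i\le r-3}e_i\,u^{p-i}v^{p-r+i},\qquad
 f_2=\sum_{r+1\le i\le p-2}e_i\,u^{p-i}v^{1-r+i}.
\end{gather*}
The polynomials $f_1$ and $f_2$ are antisymmetric and homogeneous, of degrees
$d+p-1$ and $d$, and all their exponents are even and positive. We let $t_1$
and $t_2$ denote their numbers of nonzero terms.

\section{A reciprocity law for norms of symbols}\label{reciprocity}

We use the following standard properties of norms in the Milnor $K$-theory of
fields \cite[Chapter~7]{GS}: the projection formula, the compatibility with
residue maps, and the reciprocity law
\begin{equation}\label{weil}
 \sum_{P}N_{E(P)/E}\,\partial_P\alpha=0,\qquad \alpha\in K_3^M(E(T)).
\end{equation}
Here $P$ runs over the closed points of $\PP^1_E$, and
$\partial_P\{\pi,x,y\}=\{x(P),y(P)\}$ for a uniformizer $\pi$ and units $x,y$
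at $P$.

Let $E=K(z)$, with $z$ an indeterminate, and let $\overline K_2(E)$ be the
quotient of $K_2(E)$ by the subgroup generated by $\{\zeta,z\}$. Let $\cX$ be
the semigroup of elements $\zeta^uz^m$ with $m\ge1$. For $x,y\in\cX$ and
integers $a\ge0$ and $c\ge1$, set
\[
 D_{a,c}(x,y)=\sum_{P}N_{E(P)/E}\,[T(P),\,yT(P)^a]\ \in\overline K_2(E),
\]
the sum being over the closed points at which $T^c=x$. The symbols are
defined since $x\ne1$ and $x^ay^c\ne1$.

\begin{lemma}\label{euclid}
 Suppose that $a$ and $c$ are coprime. There are pairs of nonnegative integers
 $(a_k,c_k)$, $0\le k\le n$, beginning with $(1,0)$, ending with $(a,c)$, and
 satisfying $a_kc_{k+1}-a_{k+1}c_k=\pm1$, such that
 \[
  D_{a,c}(x,y)=\sum_{k=0}^{n-1}[x^{a_k}y^{c_k},\,x^{a_{k+1}}y^{c_{k+1}}]
 \]
 for all $x,y\in\cX$.
\end{lemma}

\begin{proof}
 For $a\ge1$, apply \eqref{weil} to
 $\frac18\{\theta(T^c/x),\theta(T),\theta(yT^a)\}$. The three entries have
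 poles only at $0$ and $\infty$, and their zeros are double and pairwise
 distinct. The zeros of the first entry contribute $D_{a,c}(x,y)$, and the
 zero of the second contributes $-[x,y]$. Replacing $T$ by $T^{-1}$, we see
 that the zeros of the third contribute $-D_{c,a}(y,x)$. The residues at $0$
 and $\infty$ are combinations of symbols in $-1$, $\zeta$, and $z$, so they
 vanish in $\overline K_2(E)$. Hence
 \begin{equation}\label{swap}
  D_{a,c}(x,y)=[x,y]+D_{c,a}(y,x).
 \end{equation}
 Directly from the definition, $D_{0,1}(x,y)=[x,y]$, and
 $D_{a,c}(x,y)=D_{a-c,c}(x,xy)$ if $a\ge c$.

 We now follow the Euclidean algorithm. If $a\ge c$, take the sequence for
 $(a-c,c)$ and replace $(a_k,c_k)$ by $(a_k+c_k,c_k)$. If $0<a<c$, take the
 sequence for $(c,a)$, exchange the entries of each pair, and put $(1,0)$ in
 front.
\end{proof}

For $h\in E^\times$, let $h^*\in K^\times$ be the leading coefficient of its
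expansion in powers of $z-1$. The specialization map
\[
 \spe\colon\overline K_2(E)\to K_2(K),\qquad \{h_1,h_2\}\mapsto\{h_1^*,h_2^*\},
\]
is induced by $\alpha\mapsto\partial_{z=1}(\{1-z\}\cdot\alpha)$. It therefore
commutes with norms from constant field extensions. We have
$\theta(\zeta^uz^m)^*=\theta(\zeta^u)$ for $u\ne0$, while
$\theta(z^m)^*=-m^2$.

Let us specialize the sum in Lemma~\ref{euclid}, assuming that $x$ and $y$ are
not both powers of $z$. Write $x^{a_k}y^{c_k}=\zeta^{w_k}z^{m_k}$ with
$w_k\in\Fp$. No two consecutive $w_k$ vanish. If $w_k=0$ and $0<k<n$, then
$w_{k+1}=\pm w_{k-1}$, since $(a_{k+1},c_{k+1})$ is congruent to
$\pm(a_{k-1},c_{k-1})$ modulo $\ZZ(a_k,c_k)$. The two terms involving the
index $k$ then cancel after specialization. Thus
\begin{equation}\label{special}
 \spe D_{a,c}(x,y)=\sum_{k=0}^{n-1}[w_k:w_{k+1}]
 +\frac{\varepsilon_0}4\{m_0^2,\theta(\zeta^{w_1})\}
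 +\frac{\varepsilon_n}4\{\theta(\zeta^{w_{n-1}}),m_n^2\},
\end{equation}
where $\varepsilon_k=1$ if $w_k=0$, and the term with $\varepsilon_k$ is
omitted otherwise.

From now on, $w$ stands for $-u-v$. For a function $h$ of two variables, we
put
\[
 \delta h(u,v)=h(u,v)+h(v,w)+h(w,u).
\]

\begin{lemma}\label{manin}
 The functions $\delta f$ and $\delta(f_1+f_2)$ vanish on $\Fp^2$.
\end{lemma}

\begin{proof}
 For $a=c=1$, equation \eqref{swap} reads $[x,xy]=[x,y]+[y,xy]$. Specializing
 with $x=\zeta^uz$ and $y=\zeta^vz$ gives $\delta f(u,v)=0$ when $uvw\ne0$.
 At such points $\delta f_0=0$ as well, since $f_0(u,v)=v^d-u^d$ for
 $u,v\in\Fp^\times$. When $uvw=0$, all three terms of $\delta f$ and of
 $\delta f_0$ are zero.
\end{proof}

\begin{proposition}\label{descent}
 Let $q\equiv1\pmod p$ be a prime, $\xi$ a primitive $q$th root of unity, and
 $L=K(\xi)$. For $u,v\in\Fp^\times$ and $1\le a\le q-1$, the element
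 $N_{L/K}[\zeta^u\xi,\zeta^v\xi^a]$ lies in the subgroup of $K_2(\cO)$
 generated by the symbols $[u':v']$.
\end{proposition}

\begin{proof}
 Take $c=q$, $x=\zeta^uz^q$, and $y=\zeta^{v-au}z$. The equation $T^q=x$
 defines two closed points, $T=\zeta^uz$ and $T=\xi\zeta^uz$, with residue
 fields $K(z)$ and $L(z)$. Hence
 \[
  \spe D_{a,q}(x,y)=[u:v]+N_{L/K}[\zeta^u\xi,\zeta^v\xi^a].
 \]
 As $w_0=u$ and $w_n=v$ are nonzero, the result follows from \eqref{special}.
\end{proof}

\begin{proposition}\label{levelp}
 Let $1\le a\le p-1$, and let $(a_k,c_k)$ be the sequence attached to $(a,p)$
 in Lemma~\ref{euclid}. Then
 \[
  \sum_{k=0}^{n-1}[c_k:c_{k+1}]
  =\sum_{j\in\Fp}\bigl([j:1+aj]-[j:1]+[j:a^{-1}]\bigr).
 \]
\end{proposition}

\begin{proof}
 Take $x=z^p$ and $y=\zeta z$, and let $b=a^{-1}\in\Fp$. By definition,
 $D_{a,p}(x,y)=\sum_j[\zeta^jz,\zeta^{1+aj}z^{a+1}]$. The term with $j=0$
 specializes to $\frac14\{-1,\theta(\zeta)\}=0$. Accounting for the term with
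 $j=-b$, we find
 \[
  \spe D_{a,p}(x,y)=\sum_j[j:1+aj]+\tfrac14\{\theta(\zeta^b),(a+1)^2\}.
 \]
 In \eqref{special} we have $w_k=c_k$, $c_1=1$, and $c_{n-1}\equiv\pm b$, while
 $m_0=p$ and $m_n=p(a+1)$. So the same element equals
 \[
  \sum_k[c_k:c_{k+1}]+\tfrac14\{p^2,\theta(\zeta)\}
  +\tfrac14\{\theta(\zeta^b),p^2(a+1)^2\}.
 \]
 We compare the two expressions and use $p^2=\prod_{j\ne0}\theta(\zeta^j)$.
\end{proof}

\section{A formula at an auxiliary prime}\label{auxiliary}

Let $q$, $\xi$, and $L$ be as in Proposition~\ref{descent}, and fix a
primitive root $g$ modulo $q$. For a prime $\q$ of $K$ above $q$, let
$\lambda_\q\colon\cO^\times\to\Fp$ be the discrete logarithm to the base $g$
modulo $\q$, reduced modulo $p$. Let $\zeta_\q\in\mu_p$ be congruent to
$g^{(q-1)/p}$ modulo $\q$. Like \cite[Theorem~2.4]{MS}, the next result
expresses cup products in terms of ideal classes.

\begin{proposition}\label{derivative}
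 For $u,v\in\Fp^\times$, we have in $\cH$ that
 \[
  4\sum_{k=0}^{q-2}k\,N_{L/K}[\zeta^u\xi,\zeta^v\xi^{g^k}]
  =\sum_{\q\mid q}\lambda_\q(\theta(\zeta^u))\,\lambda_\q(\theta(\zeta^v))\,
  \iota(\q\otimes\zeta_\q).
 \]
\end{proposition}

\begin{proof}
 Write $N=N_{L/K}$, and let $\tau$ be the generator of $\Gal(L/K)$ with
 $\tau\xi=\xi^g$. The element $\epsilon_u=\theta(\zeta^u\xi)$ is a unit of
 $L$, and $N\epsilon_u=\theta(\zeta^{qu})/\theta(\zeta^u)=1$. By Hilbert's
 Theorem~90, $\epsilon_v=\tau(\beta)/\beta$ for some $\beta\in L^\times$, and
 then
 \[
  \prod_{k=0}^{q-2}\tau^k(\epsilon_v)^k=\beta^{q-1}/N\beta .
 \]
 By the projection formula, the left side of the asserted identity is
 \[
  (q-1)N\{\epsilon_u,\beta\}-\{N\epsilon_u,N\beta\}=pY,\qquad
  Y=\frac{q-1}{p}N\{\epsilon_u,\beta\}.
 \]

 It remains to compute the tame symbols of $Y$. Let $\mathfrak l\nmid pq$ be a
 prime of $K$. It is unramified in $L$, and $\beta$ has the same valuation at
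 all primes above it, since $\epsilon_v$ is a unit. The tame symbol of $Y$ at
 $\mathfrak l$ is therefore a power of $N\epsilon_u=1$.

 A prime $\q\mid q$ is totally ramified in $L$. The prime $\mathfrak Q$ above
 it has uniformizer $1-\xi$, and $\tau(1-\xi)/(1-\xi)\equiv g$ modulo
 $\mathfrak Q$. Setting $m=\ord_{\mathfrak Q}\beta$, we obtain
 \[
  g^m\equiv\tau(\beta)/\beta=\epsilon_v\equiv\theta(\zeta^v)\pmod{\mathfrak Q}.
 \]
 Thus $m\equiv\lambda_\q(\theta(\zeta^v))\pmod p$. The tame symbol of $Y$ at
 $\q$ is $\theta(\zeta^u)^{m(q-1)/p}$, which is $\zeta_\q$ raised to the power
 $\lambda_\q(\theta(\zeta^u))\lambda_\q(\theta(\zeta^v))$. The formula now
 follows from the definition of $\iota$.
\end{proof}

The following lemma takes the place of Vandiver's conjecture.

\begin{lemma}\label{pigeon}
 There is an $i$ such that neither $\eta_i$ nor $\eta_{i'}$ is a $p$th power
 in $K$.
\end{lemma}

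\begin{proof}
 The valuation of $\eta_1$ at $1-\zeta$ is prime to $p$. For $i\ge3$, the
 element $\eta_i$ can be a $p$th power only if $p\mid B_{p-i}$
 \cite[Section~8.3]{Wa}. Since $i\mapsto i'$ permutes $(p-1)/2$ indices, it
 suffices to know that the index of irregularity $s$ is less than $(p-1)/4$.
 We recall the classical proof. Orthogonality of characters gives
 \[
  \sum_{\chi\text{ odd}}|B_{1,\chi}|^2
  =(p-1)\sum_{a=1}^{p-1}\Bigl(\frac ap-\frac12\Bigr)^2<\frac{p(p-1)}{12}.
 \]
 The relative class number $h^-=2p\prod_\chi|B_{1,\chi}/2|$ is divisible by
 $p^s$. By the inequality of arithmetic and geometric means,
 $h^-<2p(p/24)^{(p-1)/4}<p^{(p-1)/4}$.
\end{proof}

\begin{proposition}\label{nonzero}
 The function $f$ is not identically zero.
\end{proposition}

\begin{proof}
 Suppose that $f=0$. By Propositions~\ref{descent} and~\ref{derivative},
 \[
  \sum_{\q\mid q}\lambda_\q(x)\lambda_\q(y)\,
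  \phi(\iota(\q\otimes\zeta_\q))=0
 \]
 for every prime $q\equiv1\pmod p$ and all $x,y$ in the group generated by the
 $\theta(\zeta^u)$ and $\cC^p$. Take $x=\eta_i$ and $y=\eta_{i'}$ as in
 Lemma~\ref{pigeon}. Replacing $\q$ by $\sigma\q$, for $\sigma\in\Delta$,
 multiplies the three factors by $\omega(\sigma)^{i-1}$,
 $\omega(\sigma)^{i'-1}$, and $\omega(\sigma)^{2-r}$. So the $p-1$ terms of
 the sum are equal, and each of them vanishes.

 The first two factors are nonzero exactly when $\q$ is inert in
 $K(\eta_i^{1/p})$ and $K(\eta_{i'}^{1/p})$, respectively. The third is
 nonzero exactly when $\q$ is inert in the unramified extension cut out by the
 nonzero character $\mathfrak a\mapsto\phi(\iota(\mathfrak a\otimes\zeta))$ of
 the class group. These three extensions are cyclic of degree $p$. By the
 Chebotarev density theorem, the primes of degree one that are inert in all
 three have density at least $1-3/p>0$, a contradiction.
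\end{proof}

\section{Relationship with period polynomials}\label{periods}

The three-term relation alone cannot force $f$ to have many terms. For $d=10$,
for instance, it is satisfied by $u^2v^2(u^2-v^2)^3$, whatever the size of
$p$. We first exclude solutions of this kind by means of
Proposition~\ref{levelp}.

\begin{proposition}\label{ordinary}
 We have $f_1\ne0$.
\end{proposition}

\begin{proof}
 The Farey triangulation, whose vertex set is $\PP^1(\QQ)$, is simply
 connected. As $f$ is antisymmetric and even in each variable,
 Lemma~\ref{manin} shows that there is a unique
 $\Psi\colon\PP^1(\QQ)\to\Fp$ with $\Psi(\infty)=0$ and
 \[
  \Psi(a'/c')-\Psi(a/c)=f(c,c')\qquad\text{whenever } ac'-a'c=\pm1 .
 \]
 A matrix $\gamma\in\Gamma_0(p)$ with lower right entry $b$ multiplies
 denominators by $b$ modulo $p$, so
 \begin{equation}\label{cocycle}
  \Psi(\gamma\alpha)=\Psi(\gamma\infty)+b^d\,\Psi(\alpha),\qquad
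  \alpha\in\PP^1(\QQ).
 \end{equation}
 In particular, $\Psi$ has period $1$, and the $\gamma$ with
 $\Psi(\gamma\infty)=0$ form a subgroup $\Gamma'$ of $\Gamma_0(p)$.

 Suppose that $f_1=0$. By Proposition~\ref{levelp},
 \[
  \Psi(a/p)=\sum_{j\in\Fp}\bigl(f(j,1+aj)-f(j,1)+f(j,a^{-1})\bigr)
 \]
 for $1\le a\le p-1$. The contribution of $f_2$ is the sum over $\Fp$ of a
 polynomial in $j$ of degree less than $p-1$, and so is zero. The contribution
 of $f_0$ is also zero, because $\sum_jf_0(j,1+aj)=a^{-d}-1$ and
 $\sum_jf_0(j,v)=-v^d$. Hence $\Gamma'$ contains all elements of $\Gamma_0(p)$
 with lower left entry $0$ or $\pm p$.

 These elements generate $\Gamma_0(p)$. Indeed, let $\gamma$ have bottom row
 $(pm,b)$ with $|m|\ge2$. Since $m\nmid b$, two consecutive integers $a$
 satisfy $|ma+b|<|m|$, and we may choose one that is prime to $p$. Multiplying
 $\gamma$ on the right by an element with first column $(a,p)$ replaces $m$ by
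 $ma+b$, and we conclude by induction.

 Thus $\Gamma'=\Gamma_0(p)$. Every cusp is $\Gamma_0(p)$-equivalent to
 $\infty$ or $0$, and $\Psi(0)=f(0,1)=0$, so \eqref{cocycle} gives $\Psi=0$.
 Since every nonzero vector of $\Fp^2$ lifts to a pair of coprime integers,
 $f=0$. This contradicts Proposition~\ref{nonzero}.
\end{proof}

We now regard $u$ and $v$ as indeterminates over $k=\overline{\mathbb F}_p$,
and we put $F=k(u/v)$. By a \emph{form} of degree $n$, we mean a homogeneous
rational function of $u$ and $v$ of that degree. The orders of a nonzero form
at the points of $\PP^1(k)$ add up to its degree. We call the three points
$u=0$, $v=0$, and $w=0$ \emph{special}. Set
\[
 \kappa(m)=0+1+\cdots+(m-2),
\]
with $\kappa(0)=\kappa(1)=0$. The following is a version in characteristic $p$
of the inequality of \cite{BM,Vo}.

\begin{lemma}\label{wronskian}
 Let $M_1,\dots,M_m$ be nonzero forms of degree $n$, with poles only at the
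 special points, that make up a minimal linearly dependent family over $F^p$.
 Write $\sum h_\nu=0$ with $h_\nu\in F^{\times p}M_\nu$, and set
 \[
  H=n-\sum_P\min_\nu\ord_Ph_\nu .
 \]
 Suppose that at the three special points at least $m_1$, $m_2$, and $m_3$ of
 the $M_\nu$, respectively, have order zero. Let $Z$ be the number of zeros of
 $M_1\cdots M_m$ away from the special points, counted with multiplicity. Then
 \[
  H\le\kappa(m)-\kappa(m_1)-\kappa(m_2)-\kappa(m_3)+Z.
 \]
 Moreover, $|\ord_P(h_\nu/h_\mu)|\le H$ for all $P$, $\mu$, and $\nu$.
\end{lemma}

\begin{proof}
 After multiplication by a common form, the $h_\nu$ become homogeneous
 polynomials of degree $H$. This gives the last assertion.

 Choose a linear polynomial $\ell=au+bv$ that vanishes at no special point,
 and put $g_\nu=h_\nu/\ell^n\in F$. For a coordinate $x$ on $\PP^1$, let
 \[
  W_\mu=\det\Bigl(\frac1{g_\nu}\frac{d^jg_\nu}{dx^j}\Bigr)_{0\le j\le m-2,\
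  \nu\ne\mu}\,(dx)^{\kappa(m)} .
 \]
 The field of constants of $d/dx$ is $F^p$, so $W_\mu\ne0$ by minimality. By
 the usual rules for Wronskians, $W_\mu$ does not depend on $x$ and is
 unchanged when all the $g_\nu$ are multiplied by one function. Since
 $\sum g_\nu=0$, the quotient $W_\mu/g_\mu$ is independent of $\mu$ up to
 sign. Its divisor has degree $-2\kappa(m)$. Choosing at each $P$ an index
 $\mu(P)$ for which $\ord_Pg_\mu$ is least, we get
 \[
  H=-2\kappa(m)-\sum_P\ord_PW_{\mu(P)} .
 \]

 To estimate the term at $P$, take a coordinate $x$ vanishing at $P$. The
 entries in row $j$ have poles of order at most $j$. If
 $\ord_Pg_\nu\equiv\rho\pmod p$ with $\rho\ge0$, then the entries in column
 $\nu$ have poles of order at most $\rho$, since $x^p$ is a constant. At the
 $l$th special point, at least $m_l-1$ columns are therefore regular, and
 $W_{\mu(P)}$ has a pole of order at most $\kappa(m)-\kappa(m_l)$. At any other
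 point, multiplying the $g_\nu$ by a common power of $x$ lets us take
 $\rho=\ord_PM_\nu$, so the pole has order at most $\sum_\nu\ord_PM_\nu$.
 Adding these bounds gives the inequality.
\end{proof}

\begin{proposition}\label{first}
 We have $r\le3t_1^2$.
\end{proposition}

\begin{proof}
 To a function $h\colon\Fp^2\to\Fp$, attach the polynomial
 \[
  \widehat h(u,v)=\sum_{(a,b)\in\Fp^2}h(a,b)(av-bu)^{r-2}.
 \]
 This operation commutes with substitutions in $\mathrm{SL}_2(\Fp)$, and hence
 with $\delta$. For $n>0$, the sum $\sum_{a\in\Fp}a^n$ is $-1$ if $p-1$
 divides $n$ and is $0$ otherwise. It follows that the polynomial attached to
 $f_1+f_2$ is
 \[
  Q(u,v)=\sum_{3\le i\le r-3}\binom{r-2}{i-1}e_i\,u^{r-1-i}v^{i-1}.
 \]
 It has exactly $t_1>0$ terms, and Lemma~\ref{manin} gives $\delta Q=0$ as a
 polynomial. In other words, $Q$ is an even period polynomial of weight $r$
 modulo $p$.

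 The identity $\delta Q=0$ is a linear relation over $k$ among $3t_1$
 monomials, with $t_1$ of each of the types $v^aw^b$, $w^au^b$, and $u^av^b$.
 All the exponents are even and positive. Choose a minimal dependent
 subfamily, with $m_1$, $m_2$, and $m_3$ members of the three types. It is also
 minimal over $F^p$, because $r-2<p$ and the $(u/v)^j$ with $0\le j<p$ are
 independent over $F^p$.

 We claim that all three types occur. Monomials of one type are independent.
 If exactly two types occurred, then by cyclic symmetry we could assume
 $m_3=0$. Setting $w=1$ would give $Q_1(u)=Q_2(u+1)$ for nonconstant even
 polynomials $Q_1$ and $Q_2$ of degree less than $p$. But then
 $Q_2(u+1)=Q_1(-u)=Q_2(u-1)$, which forces $Q_2$ to be constant.

 The chosen monomials therefore have no common zero. We apply
 Lemma~\ref{wronskian} to their relation with coefficients in $k$, for which
 $H=r-2$ and $Z=0$. This yields
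 \[
  r-2\le m_1m_2+m_2m_3+m_3m_1-2\le3t_1^2-2 .\qedhere
 \]
\end{proof}

\section{A lower bound for the rank}\label{rankbound}

Proposition~\ref{first} gives a bound of order $\sqrt p$ when $r$ is
comparable to $p$. When $r$ is small, the terms must be found in $f_2$
instead. We begin by showing that $f_2$ then has a term in which both
exponents are large. The analysis of poles in the proof is of the kind used
by Knopp \cite{Kn} for rational period functions. Set
\[
 \tilde f_1=\sum_{3\le i\le r-3}e_i\,u^{1-i}v^{1-r+i}.
\]
This is a nonzero form of degree $2-r$ that agrees with $f_1$ on
$(\Fp^\times)^2$. Its exponents lie between $4-r$ and $-2$.

\begin{lemma}\label{middle}
 If $p>14r$, then $f_2$ has a nonzero term in $u^av^b$ with
 $(p-2r+5)/3\le a<b$.
\end{lemma}

\begin{proof}
 By antisymmetry, the two exponents in a nonzero term of $f_2$ are different.
 Subtract $p-1$ from the larger one in each term, and add the resulting Laurent
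 polynomial to $\tilde f_1$. We obtain a form $\tilde f$ of degree $2-r$ that
 is antisymmetric, has even exponents, and agrees with $f_1+f_2$ on
 $(\Fp^\times)^2$. No terms cancel, since the exponents of $u$ are distinct
 modulo $p-1$.

 Let $cu^{-n}v^{n+2-r}$ be the term of $\tilde f$ with the least exponent of
 $u$. If $f_2=0$, then $2\le n\le r-4$. Otherwise $n=a+r-2$, where $a$ is
 maximal among the nonzero terms $u^av^b$ of $f_2$ with $a<b$. In either case,
 $p$ does not divide $n+2-r$. Setting $v=1$, we have
 \begin{align*}
  \delta\tilde f(u,1)&=\tilde f(u,1)-\tilde f(u,1+u)+\tilde f(1,1+u)\\
  &=-c(n+2-r)u^{1-n}+O(u^{2-n}).
 \end{align*}
 So $\delta\tilde f\ne0$, and by cyclic symmetry it has a pole of order $n-1$
 at each special point. It has no other poles. By Lemma~\ref{manin}, it
 vanishes at the other $p-2$ points of $\PP^1(\Fp)$. Therefore
 \[
  p-2\le 3(n-1)+2-r,
 \]
 or $3n\ge p+r-1$. As $p>14r$, this excludes $n\le r-4$. Hence $f_2\neq0$ and
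 $3a\ge p-2r+5$.
\end{proof}

The polynomial $\delta f_2$ need not vanish. However, we can write it in terms
of two forms with few zeros and poles, at the cost of coefficients that are
$p$th powers.

\begin{lemma}\label{error}
 We have $\delta f_2=u^pR_1+v^pR_2$, where each $(uvw)^{r-3}R_j$ is either
 zero or a homogeneous polynomial of degree $2r-8$.
\end{lemma}

\begin{proof}
 The form $\delta(f_2+u^{p-1}\tilde f_1)$ has degree $d$. Its poles lie at the
 special points and have order at most $r-4$. By Lemma~\ref{manin}, it vanishes
 at the other points of $\PP^1(\Fp)$. It thus equals $(u^pv-uv^p)G$, where $G$
 is a form of degree $-r$ with poles only at the special points, of order at
 most $r-3$. Since $w^p=-u^p-v^p$, we may take
 \[
  R_1=vG-\frac{\tilde f_1(u,v)}u+\frac{\tilde f_1(w,u)}w,\qquad
  R_2=-uG-\frac{\tilde f_1(v,w)}v+\frac{\tilde f_1(w,u)}w .
 \]
 These have degree $1-r$ and satisfy the same bounds on poles as $G$.
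\end{proof}

\begin{proposition}\label{second}
 We have $p\le14r+9t_2(t_2+2)$.
\end{proposition}

\begin{proof}
 We may assume that $p>14r$. Let $M=u^av^b$ be as in Lemma~\ref{middle}. Since
 $a+b=d$, we have $a<d/2$ and $p-b=a+r-1$.

 Consider the family consisting of the $3t_2$ monomials of the types $v^*w^*$,
 $w^*u^*$, and $u^*v^*$ that appear in $\delta f_2$, together with those of
 $u^pR_1$ and $v^pR_2$ that are nonzero. Lemma~\ref{error} gives a linear
 relation in which $M$ has a nonzero coefficient. So there is a minimal
 dependent subfamily over $F^p$ that contains $M$. Let it have $m_1$, $m_2$,
 and $m_3$ monomials of the three types, and let $H$ be as in
 Lemma~\ref{wronskian}.

 In that lemma, $m\le m_1+m_2+m_3+2$ and $Z\le2(2r-8)$. The quantity
 $\kappa(m_1+m_2+m_3+2)-\sum_l\kappa(m_l)$ is nondecreasing in each $m_l$, and
 $m_l\le t_2$. Hence
 \begin{equation}\label{upper}
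  H\le\kappa(3t_2+2)-3\kappa(t_2)+4r-16=3t_2^2+6t_2+4r-19 .
 \end{equation}

 For a lower bound, let $\|n\|$ denote the distance from an integer $n$ to
 $p\ZZ$. The last assertion of Lemma~\ref{wronskian} shows that
 $H\ge\|\ord_P(M'/M)\|$ for every point $P$ and every member $M'$ of the
 subfamily. The monomials of type $u^*v^*$ are independent over $F^p$, so we
 may choose an $M'$ that is not one of them. If $M'$ has type $v^*w^*$, the
 point $u=0$ gives $H\ge\|a\|=a$. If $M'$ has type $w^*u^*$, the point $v=0$
 gives $H\ge\min(b,a+r-1)\ge a$. Finally, suppose that $M'$ is $u^pR_1$ or
 $v^pR_2$. The order of the corresponding $R_j$ at $v=0$ lies between $3-r$ and
 $r-5$. So the order of $M'/M$ there is congruent modulo $p$ to an integer
 between $a+2$ and $a+2r-6$, and
 \[
  H\ge\min(a+2,\ p-a-2r+6)\ge\min\Bigl(a,\ \frac{p-3r+11}2\Bigr).
 \]
 By Lemma~\ref{middle} and the assumption $p>14r$, we have $H\ge(p-2r+5)/3$ in
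 all three cases. Comparing this with \eqref{upper}, we obtain
 $p\le9t_2^2+18t_2+14r-62$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
 Let $(p,r)$ be any irregular pair, and let $\langle\ ,\ \rangle_r$ be defined
 by any nonzero linear form on $\cH(\omega^{2-r})$. Then the rank of
 $\langle\ ,\ \rangle_r$ on $\cC/\cC^p$, which is the number of nonzero
 $e_{i,r}$, is at least $\sqrt{p/42}$. At least $\sqrt{r/3}$ of the $e_{i,r}$
 with $3\le i\le r-3$ are nonzero.
\end{theorem}

\begin{proof}
 The second statement is Proposition~\ref{first}. Combining it with
 Proposition~\ref{second} and using $t_1\ge1$, we have
 \[
  p\le42t_1^2+18t_2+9t_2^2\le42(t_1+t_2)^2 .
 \]
 The rank is at least $t_1+t_2$.
\end{proof}

Since $\phi$ is arbitrary, the theorem says that the elements
$(\eta_i,\eta_{r-i})_S$ span $\cH(\omega^{2-r})$, and that they still do so
after any set of fewer than $\sqrt{p/42}$ of them has been discarded. Under
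Vandiver's conjecture, $\cH$ is the sum of these eigenspaces. Discarding
nothing and applying Nakayama's lemma, we recover the statement of
\cite[Conjecture~5.3]{MS}.

\begin{corollary}\label{nonunique}
 The existence assertion of \cite[Theorem~5.1]{MS} holds for every irregular
 pair. Its uniqueness assertion fails for $p=89209$ and $r=(p+3)/2$.
\end{corollary}

\begin{proof}
 The linear relations in that theorem come from Steinberg relations, so the
 nonzero vector $(e_{i,r})_i$ satisfies them. It is noted in
 \cite[Section~5]{MS} that the stated pair is irregular and admits a nonzero
 solution supported on $i=1$ and $i=r-1$. By Theorem~\ref{main}, the two
 solutions are not proportional.
\end{proof}

\begin{corollary}\label{tower}
 Let $K_n=\QQ(\mu_{p^n})$. The pairing
 $\langle x,y\rangle=\phi(\cor_{K_n/K}(x\cup y))$ on the cyclotomic $p$-units
 of $K_n$ has rank at least $p^{n-1}\sqrt{p/42}$.
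\end{corollary}

\begin{proof}
 Let $I$ be the set of $i$ with $e_i\ne0$, and let $\Gamma=\Gal(K_n/K)$. Choose
 cyclotomic $p$-units $\tilde\eta_i$ of $K_n$ with norm $\eta_i$. The pairing
 is $\Gamma$-invariant. Its Gram matrix on the $\gamma\tilde\eta_i$, with
 $\gamma\in\Gamma$ and $i\in I$, is therefore that of the endomorphism of
 $\Fp[\Gamma]^I$ with entries
 $\sum_\gamma\langle\tilde\eta_i,\gamma\tilde\eta_j\rangle\gamma$. By the
 projection formula, the augmentations of these entries form the invertible
 matrix $(\langle\eta_i,\eta_j\rangle_r)_{i,j\in I}$. As $\Fp[\Gamma]$ is local,
 the Gram matrix is invertible.
\end{proof}

\section{Pairing with a single unit}\label{oneunit}

In the last two sections, $p$ is an irregular prime satisfying Vandiver's
conjecture. Then $\cH$ is the sum of $s$ one-dimensional eigenspaces, where $s$
is the index of irregularity. Let $t$ be the least of the ranks of the $s$
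pairings $\langle\ ,\ \rangle_r$. By Theorem~\ref{main}, $t\ge\sqrt{p/42}$.

Introduce variables $X_1,X_3,\dots,X_{p-2}$, with indices read modulo $p-1$.
For $x=\prod\eta_i^{X_i}$, the map $y\mapsto(x,y)_S$ on the span of the
$\eta_j$ has the matrix
\[
 \mathbf A=\bigl(e_{r-j,r}\,X_{r-j}\bigr)_{j,r},
\]
with a row for each odd $j$ modulo $p-1$ and a column for each irregular index
$r$. Every column has at least $t$ nonzero entries, and no variable occurs
twice in a row or in a column.

\begin{lemma}\label{minors}
 The locus in $\mathbb A^{(p-1)/2}$ on which $\mathbf A$ has rank less than $s$
 has codimension at least $\lfloor t/s\rfloor$.
\end{lemma}

\begin{proof}
 Consider any matrix with $s$ columns whose entries are scalar multiples of
 variables, with no variable repeated in a row or a column. We claim that it
 has a nonzero minor of size $s$ if each column has at least $s$ nonzero
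 entries. Take a variable $X$ that occurs, say $m$ times, and delete the $m$
 rows and $m$ columns that contain it. By induction, what remains has a nonzero
 minor of size $s-m$. Restoring the deleted rows and columns gives a minor of
 size $s$ in which the coefficient of $X^m$ is nonzero. This proves the claim.

 Suppose that the locus has a component of codimension $b<\lfloor t/s\rfloor$.
 Then there are $b$ variables such that the remaining ones are algebraically
 independent on this component. These $b$ variables occur in at most $bs$ rows
 of $\mathbf A$. After we delete those rows, each column still has at least
 $t-bs\ge s$ nonzero entries. The claim gives a nonzero polynomial in the
 remaining variables that vanishes on the component, a contradiction.
\end{proof}

\begin{theorem}\label{single}
 Suppose that $p$ satisfies Vandiver's conjecture and that $42s^2\le p$. Then
 $(x,\cC)_S=\cH$ for a proportion at least $1-s/p$ of the classes
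 $x\in\cC/\cC^p$. For any such $x$, every element of $K_2(\cO)\otimes\zp$ has
 the form $\{x,y\}$ with $y\in\cC$.
\end{theorem}

\begin{proof}
 We have $t\ge s$, so $\mathbf A$ has a nonzero minor of size $s$ by
 Lemma~\ref{minors}. This is a polynomial of degree $s$, and so it vanishes on
 a proportion at most $s/p$ of the $\Fp$-points. As $\zeta$ pairs trivially
 with $\cC$, the first statement follows. For the second, $y\mapsto\{x,y\}$ is
 a homomorphism to a finite abelian $p$-group that is surjective modulo $p$.
\end{proof}

\section{Relationship with Iwasawa modules}\label{greenberg}

Let $\tilde K$ be the compositum of the $\zp$-extensions of $K$, and set
$n=(p-1)/2$. Since Leopoldt's conjecture holds for $K$, we have
$\tilde\Gamma=\Gal(\tilde K/K)\simeq\zp^{n+1}$, and
$\tilde\Lambda=\zp[[\tilde\Gamma]]$ has dimension $n+2$. Let $X_\infty$ be the
Galois group of the maximal unramified abelian pro-$p$ extension of
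$\tilde K$. Greenberg conjectured that the annihilator of $X_\infty$ has height
at least $2$ \cite[Conjecture~3.5]{Gr}. For cyclic $A_K$, McCallum and Sharifi
deduced this from nontriviality of the pairing \cite[Corollary~10.5]{MS}, and
Sharifi used cup products to prove it for $p<1000$ \cite{ShGal}. The bound on
the rank gives a bound on the height that grows with $p$.

\begin{theorem}\label{height}
 Let $p$ be an irregular prime satisfying Vandiver's conjecture. The
 annihilator of $X_\infty$ in $\tilde\Lambda$ has height at least
 \[
  \lfloor t/s\rfloor\ \ge\ \bigl\lfloor s^{-1}\sqrt{p/42}\bigr\rfloor .
 \]
\end{theorem}

\begin{proof}
 Put $b=\lfloor t/s\rfloor\le n$. We must show that $X_\infty$ has Krull
 dimension at most $n+2-b$. Let
 $W=\varprojlim H^2(G_{K',S},\zp(1))$, the limit being taken under
 corestriction over the finite extensions $K'$ of $K$ in $\tilde K$. By Kummer
 theory, the inverse limit of the $p$-parts of the $S$-class groups embeds in
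 $W$. That limit is the quotient of $X_\infty$ by the subgroup generated by
 the decomposition groups above $p$. These groups are procyclic. There are
 finitely many of them, because the inertia group of the unique prime of $K$
 above $p$ has finite index in $\tilde\Gamma$. They therefore generate a module
 of dimension at most $1$, and it suffices to prove that
 $\dim W/pW\le n+1-b$.

 Let $\Omega=\Fp[[\tilde\Gamma]]$, with maximal ideal $\m$, and let $G_{K,S}$
 act on $\Omega$ through the inverse of its map to $\tilde\Gamma$. We identify
 $\mu_p$ with $\Fp$ by means of $\zeta$ and omit $G_{K,S}$ from the notation
 for cohomology. Since $G_{K,S}$ has $p$-cohomological dimension at most $2$,
 Shapiro's lemma identifies $W/pW$ with $V=H^2(\Omega)$, and
 $V/\m^jV=H^2(\Omega/\m^j)$ for all $j$. In particular, $V/\m V=\cH$. The
 sequence $0\to\m/\m^2\to\Omega/\m^2\to\Fp\to0$ yields an exact sequence
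 \[
  H^1(\Fp)\to\cH\otimes\m/\m^2\to\m V/\m^2V\to0 .
 \]
 The second map is multiplication. Up to sign, the first is cup product with
 the natural homomorphism $G_{K,S}\to\tilde\Gamma/\tilde\Gamma^p=\m/\m^2$.

 Cyclotomic $p$-units are universal norms from $\QQ(\mu_{p^\infty})$, so their
 Kummer characters factor through $\tilde\Gamma$ \cite[Lemma~10.3]{MS}. By
 Vandiver's conjecture, those of $\zeta,\eta_1,\eta_3,\dots,\eta_{p-2}$ are
 independent, and so they form a basis of $\Hom(\tilde\Gamma,\Fp)$. Let
 $X_0,X_1,X_3,\dots,X_{p-2}$ be the dual basis of $\m/\m^2$. Then $\gr\Omega$
 is the polynomial ring on these elements. Since $(\zeta,\eta_j)_S=0$, the
 first map above takes $\eta_j$ to
 $\pm\sum_i(\eta_i,\eta_j)_S\otimes X_i$, which is the $j$th row of $\mathbf A$
 up to sign. Hence $\gr V$ is a quotient of $(\gr\Omega)^s$ modulo the rows of
 $\mathbf A$, and it is annihilated by the minors of size $s$.
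 Lemma~\ref{minors} now gives $\dim V=\dim\gr V\le n+1-b$.
\end{proof}

In particular, under Vandiver's conjecture, the height is at least
$\sqrt{p/42}$ when $A_K$ is cyclic and nontrivial, and Greenberg's conjecture
holds for $K$ whenever $168s^2\le p$.

\end{document}
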